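\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}\def\oo{\mathfrak{o}}
\def\cO{\mathcal{O}}\def\cU{\mathcal{U}}\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}\def\cH{\mathcal{H}}\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}\def\cL{\mathcal{L}}
\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}\def\Sp{\mathrm{Sp}}\def\GL{\mathrm{GL}}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\tr}{tr}
\begin{document}
\title[Subvarieties of compact quotients]{Subvarieties with Zariski dense
monodromy in compact quotients of the classical complex Lie groups}
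\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct compact subvarieties with Zariski dense monodromy in compact
quotients of complex simple Lie groups of higher rank. Every compact quotient of
$\SO_n(\C)$ with $n\ge5$ odd contains such a curve, and each of the groups
$\SL_n(\C)$, $\SO_n(\C)$, $\Sp_{2n}(\C)$ has a compact quotient containing one.
For $n=12k+8$, $k\ge1$, a compact quotient of $\SO_n(\C)$ contains such
subvarieties, of general type, in every dimension from one to eight. They are
obtained from a second order Fuchsian equation with arithmetic monodromy, by the
Euler transformation and by an analogous transformation attached to rational
elliptic surfaces.
\end{abstract}
\maketitle

\section{Introduction}\label{sc1}
For the compact quotients of $\SL_2(\C)$, Huckleberry and Winkelmann \cite{HW}
and Ghys \cite{Gh} asked whether they can contain holomorphic curves of genus at
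least two. This is known as the Margulis problem. Biswas, Dumitrescu, Heller and
Heller \cite{BDHH} found the first example, and Lin and Markovi\'c \cite{LM}
recently proved that every such quotient contains curves of this kind.

Let $G$ be a connected complex semisimple Lie group and $\Gamma$ a cocompact
lattice. The manifold $G/\Gamma$ is not K\"ahler and has no hypersurfaces
\cite{HM}; its other subvarieties were studied in \cite{HW}, \cite{Wi}. As Ghys
observed (cf.\ \cite{CDHL}), a holomorphic map from a compact manifold $Z$ to
$G/\Gamma$ amounts to an integrable system
\begin{equation}\label{1.1}
d\Psi+A\Psi=0,\qquad A\in H^0(Z,\Omega^1)\otimes\operatorname{Lie}G,
\end{equation}
with a solution whose monodromy lies in $\Gamma$. We call an irreducible compact
subvariety of $G/\Gamma$ \emph{non-degenerate} if the fundamental group of its
normalisation has Zariski dense image in $G$. Such a subvariety lies in no orbit
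of a proper algebraic subgroup, and if it is a curve, its genus is at least two.
Curves which a quotient of higher rank inherits from a subgroup $\SL_2(\C)$ are
degenerate.

On curves of genus $g$ the systems \eqref{1.1} depend on $(g-1)(\dim G+3)$
parameters, and the character variety has dimension $2(g-1)\dim G$ (cf.\
\cite{BD}). These numbers agree for $\SL_2(\C)$, and the proof in \cite{LM} uses
the fact that the monodromy map is then generically open. For a simple group of
higher rank the image of this map has positive codimension, and the count gives
no reason for it to contain a representation into a lattice. As far as we know,
no non-degenerate proper subvariety has been found for any such group, and none
of dimension greater than one for any simple group.

In this paper we solve the Margulis problem, in this non-degenerate form, for
all compact quotients of the odd orthogonal groups of higher rank, and we give
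examples for the other classical groups (cf.\ Theorems \ref{thm2.1} and
\ref{thm2.2}). We also find non-degenerate subvarieties of dimension up to eight
(cf.\ Theorem \ref{thm2.3}). Each of our systems \eqref{1.1} is a Gauss--Manin
connection on the cohomology of a second order Fuchsian equation. For that
equation the number of parameters does match the number of conditions, and we
can prescribe arithmetic monodromy data (cf.\ Theorem \ref{thm2.4}).

The proofs use several known techniques. The Fuchsian equation is decomposed
into hypergeometric ones as in Jimbo \cite{Ji}. The resulting conditions have
the form $q^{2\sigma}=\text{const}\cdot(1+o(1))$ with $\sigma\notin\R$, and are
solved by the device which locates zeros and poles of Painlev\'e transcendents
along spirals in Guzzetti \cite{Gu} and Shimomura \cite[\S7.1]{Sh}. The Euler
transformation is treated as a variation of parabolic cohomology, following
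\cite{Ka}, \cite{DW}. For elliptic surfaces we use Manin's map \cite{Mn} and
Stiller's description of parabolic cohomology by locally exact inhomogeneous
equations \cite{St} (see also \cite{DK}).

Section \ref{sc2} contains the statements. The Fuchsian equation is constructed
in Section \ref{sc3}, and Section \ref{sc4} collects lemmas on its cohomology
and on lattices. The orthogonal and special linear curves are obtained in
Section \ref{sc5}. In Section \ref{sc6} we derive a system \eqref{1.1} from
rational elliptic surfaces, and in Section \ref{sc7} we deduce from it the
subvarieties of higher dimension and the symplectic curves.

Our notation is as follows:

(1) $K\subset\C$, $K\not\subset\R$, is a number field with exactly one complex
place and at least one real place, and $\oo$ is its ring of integers;

(2) $\langle d_1,\dots,d_k\rangle$ is the quadratic form $\sum d_jx_j^2$, and
$\perp$ is the orthogonal sum;

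(3) $E_{ij}$ are the matrix units, and
$U(\nu)=\left(\begin{smallmatrix}1&\nu\\0&1\end{smallmatrix}\right)$;

(4) for a local system $\cU$ on the complement of a finite set in $\P^1$,
$H(\cU):=H^1(\P^1,\jmath_*\cU)$, where $\jmath$ is the inclusion.

\section{Main results}\label{sc2}
\subsection{Curves}
\begin{thm}\label{thm2.1}
$(1)$ Let $Q$ be a quadratic form in $n\ge3$ variables over $K$ which is
definite at every real place, and let $\Gamma\subset\SO(Q,\C)$ be commensurable
with $\SO(Q,\oo)$. Then $\SO(Q,\C)/\Gamma$ contains a non-degenerate curve.

$(2)$ If $n\ge5$ is odd, then $\SO_n(\C)/\Gamma$ contains a non-degenerate curve
for every cocompact lattice $\Gamma$.
\end{thm}
\begin{rem}
These curves are given by \eqref{1.1} with
$$
A=\sum_{j=1}^{n-1}c_j(E_{0j}-E_{j0})\frac{dz}{\sqrt{z(z-1)(z-t_j)}}
$$
on a finite covering of the $z$-sphere, for suitable constants $c_j$, $t_j$.
\end{rem}
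\begin{thm}\label{thm2.2}
Let $n\ge2$, and let $G$ be $(1)$ $\SL_n(\C)$ or $(2)$ $\Sp_{2n}(\C)$. For every
$K$ there is a cocompact lattice $\Gamma\subset G$, arithmetic over $K$, such
that $G/\Gamma$ contains a non-degenerate curve.
\end{thm}

\subsection{Subvarieties of higher dimension}
\begin{thm}\label{thm2.3}
Let $G=\SO_{12k+8}(\C)$, $k\ge1$. For every $K$ there is a cocompact lattice
$\Gamma\subset G$, arithmetic over $K$, such that $G/\Gamma$ contains a
non-degenerate subvariety of each dimension $d=1,\dots,8$. These subvarieties
are images of projective manifolds and are of general type.
\end{thm}
\begin{rem}
We do not treat the exceptional groups or arbitrary lattices of types $A$, $C$,
$D$. We do not know whether non-degenerate proper subvarieties of dimension
greater than eight exist for a simple group.
\end{rem}

\subsection{Monodromy data}
With $\vartheta=x\,d/dx$, consider the equation
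\begin{equation}\label{2.1}
\vartheta^2y=R(x)y,\qquad R(x)=R_0(x)+\sum_{j=1}^k\frac{m_jx}{(1-x)(x-t_j)},
\end{equation}
where
$$
R_0(x)=\frac{\sigma_0^2}{1-x}+\Bigl(\beta^2-\frac14\Bigr)\frac{x}{(1-x)^2}.
$$
Its exponents are $\pm\sigma_0$ at $0$, $\frac12\pm\beta$ at $1$, $(0,1)$ at
$t_1,\dots,t_k$, and $(0,0)$ at $t_0:=\infty$. The monodromy lies in
$\SL_2(\C)$, with traces $T_0:=2\cos2\pi\sigma_0$ at $0$ and
$T_{k+1}:=-2\cos2\pi\beta$ at $1$. Put $\gamma:=T_0-T_{k+1}$.
\begin{thm}\label{thm2.4}
Suppose that $\gamma\ne0$. Let $\nu_0,\dots,\nu_k\in\C\setminus\{0\}$ satisfy
$\sum\nu_j=1$ and
$$
T_j:=T_0-\gamma(\nu_1+\dots+\nu_j)\notin[-2,2]\qquad(1\le j\le k).
$$
Then there exist distinct $t_1,\dots,t_k\in\C\setminus\{0,1\}$, nonzero
$m_1,\dots,m_k$, a closed topological disc $D\subset\P^1\setminus\{0,1\}$ with
$t_0,\dots,t_k$ in its interior, and a fundamental system $(y_1,y_2)$ of
\eqref{2.1} with the following properties.

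$(\mathrm i)$ A simple positive loop in $D$ around $t_j$ alone has monodromy
$U(\nu_j)$ $(0\le j\le k)$.

$(\mathrm{ii})$ Outside $D$ the monodromy is generated by $U(1)$ and
$M_0=\left(\begin{smallmatrix}0&1/\gamma\\-\gamma&T_0\end{smallmatrix}\right)$.
\end{thm}
\begin{rem}
General realisation theorems for second order equations are found in \cite{GKM},
\cite{FG}. We need the exponents themselves, not only their classes modulo $\Z$,
and give a direct proof for the data above.
\end{rem}

\section{Proof of Theorem \ref{thm2.4}}\label{sc3}
Put $r_j=t_j$ $(1\le j\le k)$, $r_{k+1}=1$ and $q_j=r_j/r_{j+1}$. Thus
$t_j=q_j\cdots q_k$, and we let $q=(q_1,\dots,q_k)$ range over a small polydisc
centred at $0$. By the $j$th chart we mean the coordinate $\xi=x/r_j$ on
$1/3<|\xi|<3$ if $j\le k$, and on $|\xi|>1/3$ if $j=k+1$. In each chart $R$ is
holomorphic in $(m,q)$, also where some $q_i$ vanish. At $q=0$ it becomes
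\begin{equation}\label{3.1}
s_{j-1}+\frac{m_j\xi}{\xi-1}\quad(j\le k),\qquad
\frac{s_k}{1-\xi}+\Bigl(\beta^2-\frac14\Bigr)\frac{\xi}{(1-\xi)^2}\quad(j=k+1),
\end{equation}
where $s_j=\sigma_0^2+m_1+\dots+m_j$. These limit equations are singular only at
$0,1,\infty$.

Choose $\sigma_j$ with $2\cos2\pi\sigma_j=T_j$ $(1\le j\le k)$. By assumption
$\sigma_j\notin\R$. The trace of the monodromy along $|x|=2|r_j|$ is holomorphic
in $(m,q)$ and equals $2\cos2\pi\sqrt{s_j}$ at $q=0$. At $s_j=\sigma_j^2$ the
Jacobian matrix of these traces with respect to $m$ is triangular and
invertible. Hence there is a holomorphic $m=m(q)$, with $s_j=\sigma_j^2$ at
$q=0$, for which the traces are identically $T_1,\dots,T_k$.

Near $|\xi|=2$ in the $j$th chart, and near $|\xi|=1/2$ in the $(j+1)$st, there
are now solutions $\xi^{\pm\sigma_j}f_j^\pm$ with $f_j^\pm$ single-valued. At
$q=0$ they are Frobenius solutions of the limit equations at $\infty$ and $0$,
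respectively, so the constant Laurent coefficient of $f_j^\pm$ is nonzero. We
normalise it to be $1$. Then $f_j^\pm$ is holomorphic in $q$. This normalisation
is invariant under rescaling of $x$. Therefore, when all $q_i\ne0$, the two
charts give the same function $f_j^\pm$ on $|r_j|<|x|<|r_{j+1}|$.

For $j\le k$ let $\varphi_j=(\xi-1)(1+O(\xi-1))$ be the holomorphic solution at
$t_j$, continued along $1/2\le\xi\le2$. Let $\varphi_{k+1}=1+O(1/x)$ be the
holomorphic solution at $\infty$, continued to $x=1/2$ along a fixed path which
avoids $1$ and on which $|x|$ is strictly monotone. Write
\begin{alignat*}{2}
\varphi_j&=a_j^+\xi^{\sigma_j}f_j^++a_j^-\xi^{-\sigma_j}f_j^-&\qquad&
\text{near $\xi=2$ in the $j$th chart},\\
\varphi_{j+1}&=b_j^+\xi^{\sigma_j}f_j^++b_j^-\xi^{-\sigma_j}f_j^-&&
\text{near $\xi=1/2$ in the $(j+1)$st chart}.
\end{alignat*}
The coefficients are holomorphic in $q$ and do not vanish at $q=0$. Indeed,
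otherwise some $\varphi_i$ would be a common eigenvector of the monodromy of the
$i$th limit equation, with eigenvalue $1$ at one singular point. The traces
$T_{i-1}$, $T_i$ at the other two points would then be equal. But their
difference is $\gamma\nu_i$ if $i\le k$, and $\gamma\nu_0$ if $i=k+1$.

A choice of $\log q_j$ determines a logarithmic spiral from $2r_j$ to
$r_{j+1}/2$ along which $(x/r_{j+1})^{\sigma_j}=q_j^{\sigma_j}(x/r_j)^{\sigma_j}$.
Along it $\varphi_j$ continues to a multiple of $\varphi_{j+1}$ if and only if
\begin{equation}\label{3.2}
q_j^{2\sigma_j}=\frac{a_j^+b_j^-}{a_j^-b_j^+}=:e^{\psi_j(q)},
\end{equation}
where $\psi_j$ is holomorphic near $0$. Since $\sigma_j\notin\R$, we can choose
$n_j\in\Z$ making $|e^{\pi in_j/\sigma_j}|$ arbitrarily small. Then
$$
q\longmapsto\Bigl(\exp\frac{\psi_j(q)+2\pi in_j}{2\sigma_j}\Bigr)_{1\le j\le k}
$$
is a contraction of a small closed polydisc. Its fixed point has all $q_j\ne0$
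and solves \eqref{3.2}.

The segments, the spirals and the last path form an arc from $0$ through
$t_1,\dots,t_k$ to $\infty$ on which $|x|$ increases. Let $D$ be a thin closed
neighbourhood of its part from $t_1$ to $\infty$. Then $y_1:=\varphi_1$ is
single-valued on $D$. For any second solution $y_2$ the monodromy in $D$ around
$t_j$ is thus $U(\nu_j')$ for some $\nu_j'$. Let $M_0$ be the monodromy of a
loop reaching $0$ along the arc, and $c$ its lower left entry. The circle
$|x|=2|r_j|$ meets the arc once, and a loop around the whole arc separates it
from $1$. Since $\tr M_0U(\nu)=T_0+c\nu$, we obtain
$$
T_0+c(\nu_1'+\dots+\nu_j')=T_j,\qquad T_0+c(\nu_0'+\dots+\nu_k')=T_{k+1}.
$$
Hence $c\ne0$. Rescaling $y_2$ we make $c=-\gamma$, and then $\nu_j'=\nu_j$.
Adding a multiple of $y_1$ to $y_2$ gives $M_0$ the required form. Finally
$m_j\ne0$, because the monodromy at $t_j$ is nontrivial. \qed

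\section{Lemmas on local systems}\label{sc4}
\subsection{Integral monodromy data}
We use only the three cases
$$
(\sigma_0,\beta)=(0,0),\ (\tfrac16,\tfrac16),\ (\tfrac16,\tfrac14),
\quad\text{in which}\quad(T_0,\gamma)=(2,4),\ (1,2),\ (1,1).
$$
For $\nu\in K^{k+1}$ let $\Lambda_\nu$ be the space
$\{x\in K^{k+1};\ \sum\nu_jx_j=0\}$ with the form $\sum\nu_jx_j^2$.
\begin{lem}\label{lem4.1}
Every non-degenerate quadratic space $\Lambda$ of dimension $k$ over $K$ is
isometric to $\Lambda_\nu$ for some $\nu\in\oo^{k+1}$ satisfying the
suppositions of Theorem $\ref{thm2.4}$.
\end{lem}
\begin{proof}
For $d\in\oo\setminus\{0\}$ we first solve $c^2+ds^2=1$ in $\oo$ with $|c|\ge3$.
By Dirichlet's theorem, $K'=K(\sqrt{-d})\subset\C$ has a unit $\varepsilon$ with
$|\varepsilon|>1$ whose absolute value at every other infinite place is less
than $1$. If $K'\ne K$, replace $\varepsilon$ by its ratio to its conjugate over
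$K$. As $K\not\subset\R$, we still have $|\varepsilon|>1$. Replace
$\varepsilon$ by a high power congruent to $1$ modulo $2\sqrt{-d}$. Then
$c=(\varepsilon+\varepsilon^{-1})/2$,
$s=(\varepsilon-\varepsilon^{-1})/(2\sqrt{-d})$ is a solution.

Write $\Lambda=\langle d_1,\dots,d_k\rangle$ with $d_j\in\oo$, take such
solutions $(c_j,s_j)$, and put
$$
\nu_0=(c_1\cdots c_k)^2,\qquad\nu_j=d_j(c_1\cdots c_{j-1}s_j)^2 .
$$
Then $\nu_1+\dots+\nu_j=1-(c_1\cdots c_j)^2$. So $\sum\nu_j=1$ and
$|T_j|=|T_{k+1}+\gamma(c_1\cdots c_j)^2|>2$. The form
$\langle\nu_0,\dots,\nu_k\rangle$ is isometric to $\langle1\rangle\perp\Lambda$.
Splitting off the vector $(1,\dots,1)$ shows that it is also
$\langle1\rangle\perp\Lambda_\nu$. Witt's cancellation theorem applies.
\end{proof}
Fix such a $\nu$ and an equation \eqref{2.1} given by Theorem \ref{thm2.4}. Let
$\cV$ be the local system spanned over $K$ by $y_1,y_2$, with the alternating
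form $(y_1,y_2)\mapsto1$. It contains the invariant lattice
$\oo y_1+\oo\gamma y_2$. Outside $D$ it is defined over $\Q$. There it is
irreducible, since $\gamma\ne0$, and so is determined by its three local traces.
Thus outside $D$ it is isomorphic to the local system of $\vartheta^2y=R_0y$.
Denote the latter, with the rational structure and the form so obtained, by
$\cV_0$. Up to isometry $\cV_0$ does not depend on $\nu$. Indeed, by absolute
irreducibility the rational structure is unique up to isomorphism and the form
up to a factor, and the normalisation at $\infty$ fixes this factor modulo
squares.

\subsection{Parabolic cohomology}
A non-degenerate flat alternating form on $\cU$ induces by the cup product a
non-degenerate quadratic form on $H(\cU)$. An $\oo$-lattice in $\cU$ induces one
in $H(\cU)$. Both are flat in families in which the punctures do not collide.
\begin{lem}\label{lem4.2}
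Let $\cU_0$, $\cU$ be local systems over $\Q$, $K$ with non-degenerate
alternating forms, and suppose that $\cU_0$ has no nonzero global section. Let
$D_1,\dots,D_e\subset\P^1$ be disjoint discs identified with $D$ preserving
orientation, and $W$ a non-degenerate quadratic space over $\Q$. Suppose that,
compatibly with the forms, $\cU\cong\cU_0\otimes K$ outside these discs, and
$\cU_0\cong\cV_0\otimes W$, $\cU\cong\cV\otimes W$ on each of them. Then
$$
H(\cU)\cong(H(\cU_0)\otimes K)\perp(\Lambda_\nu\otimes W)^{\perp e}.
$$
\end{lem}
\begin{proof}
Neither system has $H^0$, nor by duality $H^2$. Each of the $ek$ additional
punctures lowers the Euler characteristic by $\dim W$, so the two sides have the
same dimension. Classes with disjoint supports are orthogonal. The cohomology
with compact support in the complement of the discs and the punctures maps onto
$H(\cU_0)\otimes K$, and hence contains a subspace isometric to it. It remains
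to find $\Lambda_\nu$ in $H^1_c(\operatorname{int}D,\jmath_*\cV)$.

The exact sequence $0\to Ky_1\to\jmath_*\cV\to\jmath_!K\to0$ on $D$ embeds this
group in $H^1_c(\operatorname{int}D,\jmath_!K)=K^{k+1}$. We compute over $\C$.
Put $\ell=(2\pi)^{-1}\sum_{j=0}^k\nu_j\arg(x^{-1}-t_j^{-1})$, so that
$y_2-\ell y_1$ is single-valued. Let $f$ be a smooth function with compact
support in $\operatorname{int}D$, equal to a constant $x_j$ near $t_j$. By
Stokes' theorem
$$
\int df\wedge d\ell=-\sum\nu_jx_j,\qquad
\int f\,df\wedge d\ell=-\frac12\sum\nu_jx_j^2 .
$$
If $\sum\nu_jx_j=0$, there is a form $\varpi$ with compact support in the
punctured disc such that $d\varpi=-df\wedge d\ell$. Then
$df\,(y_2-\ell y_1)+\varpi\,y_1$ is closed, and its class corresponds to
$(x_j)$. Its square is
$-2\int df\wedge\varpi=-2\int f\,df\wedge d\ell=\sum\nu_jx_j^2$.
\end{proof}

Let $L$ be a second order Fuchsian operator from $\cO_{\P^1}(-1)$ to meromorphic
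sections of a line bundle. Let $S$ be a finite set containing its singular
points, and $\cU$ its kernel on $\P^1\setminus S$. For $\eta$ holomorphic outside
$S$, the differences of local solutions of $Lh=\eta$ define a class
$[\eta]\in H^1(\P^1\setminus S,\cU)$, and $[Lh]=0$ for $h$ holomorphic on
$\P^1\setminus S$. This group contains $H(\cU)$, and enlarging $S$ acts on it
injectively. We call $\eta$ \emph{locally exact} if $Lh=\eta$ has a holomorphic
solution near every point of $\P^1$.
\begin{lem}\label{lem4.3}
Suppose that the sections of $\jmath_*\cU$ are holomorphic at $S$. If $\eta\ne0$
is locally exact, then $[\eta]$ is a nonzero element of $H(\cU)$.
\end{lem}
\begin{proof}
The local holomorphic solutions give a cocycle in $\jmath_*\cU$. If it is a
coboundary, then $\eta=Lh$ with $h\in H^0(\cO(-1))=0$.
\end{proof}
Suppose that $L$ and $\eta$ depend holomorphically on parameters, and that
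$\delta$ is a differentiation in the parameters which commutes with $L$ and
annihilates the flat sections of $\cU$. Applying $\delta$ to the cocycle, we see
that the Gauss--Manin connection is given by
\begin{equation}\label{4.1}
\nabla[\eta]=[\delta\eta].
\end{equation}

\subsection{Lattices}
The density assertion in the next lemma is known (cf.\ \cite{BHS},
\cite{BDHHS}); we include its short proof.
\begin{lem}\label{lem4.4}
Let $d+A$ be a flat holomorphic connection on the trivial bundle $Z\times E$
over a connected projective manifold. Suppose that

$(\mathrm a)$ the values of $A$ generate the Lie algebra of a connected
semisimple group $G\subset\GL(E)$;

$(\mathrm b)$ on a dense Zariski open set the flat sections form the local
system $\cH\otimes_K\C$, where $\cH$ contains a flat $\oo$-lattice and carries a
flat quadratic form which is definite at every real place.

Then $G$ is defined over $K$, and the stabiliser $\Gamma\subset G(K)$ of the
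lattice is a cocompact lattice in $G$. System \eqref{1.1} defines a holomorphic
map $f:Z\to G/\Gamma$ with $f_*\pi_1(Z)$ Zariski dense. Its image is a
non-degenerate subvariety whose dimension is the generic rank of
$A:TZ\to\operatorname{Lie}G$.
\end{lem}
\begin{proof}
The solution $\Psi$ equal to $1$ at a base point takes values in $G$. Let $G'$
be the Zariski closure of its monodromy group. By Chevalley's theorem $G'$ is
the stabiliser of a line $l$ in a representation of $G$. Then $\Psi l$ is a
holomorphic map from $Z$ to a projective space, and the tautological bundle
pulls back to a flat bundle. This has degree zero on every curve, so the map is
constant. Thus $\Psi$ takes values in $G'$, and $G'=G$ by (a).

By (b) the monodromy group consists of $K$-points of the orthogonal group of a
fibre of $\cH$ and preserves the lattice. So $G$ is a $K$-subgroup of this
orthogonal group. It is compact at the real places, and therefore anisotropic.
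By the theorem of Borel and Harish-Chandra \cite{BHC}, $\Gamma$ is discrete and
cocompact in $G(K\otimes\R)$, hence in its only non-compact factor $G$. Put
$f=\Psi\bmod\Gamma$. The last assertion holds because $f$ factors through the
normalisation of its image.
\end{proof}
Passing to a finite unramified covering of $Z$, we may replace $\Gamma$ by any
commensurable lattice.

\section{Proofs of Theorems \ref{thm2.1} and \ref{thm2.2}, (1)}\label{sc5}
\subsection{The Euler transformation}
Let $k=n-1$, $\epsilon\in\{0,\frac13\}$, $\sigma_0=\beta=\epsilon/2$, and
$p(x)=x(x-1)$. The substitution
$u=x^{\epsilon/2}(1-x)^{-(1+\epsilon)/2}y$ takes \eqref{2.1} to
$$
Lu:=\cL u+\sum_{j=1}^k\frac{m_ju}{x-t_j}=0,\qquad
\cL=p\,\partial_x^2+(p'+\epsilon)\partial_x+\frac14 .
$$
The exponents at $0,1,\infty$ are $(0,\epsilon)$, $(0,-\epsilon)$,
$(\frac12,\frac12)$. For $z\in\C\setminus\{0,1,t_1,\dots,t_k\}$ we let $L$ act on
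the expressions $(x-z)^{1/2}f$, where $f$ is a local section of
$\cO(-\infty)\cong\cO(-1)$. Its kernel is $\cV\otimes_K\chi$, where $\chi$ is
the complex local system spanned by
$$
x^{\epsilon/2}(1-x)^{-(1+\epsilon)/2}(x-z)^{-1/2}.
$$
The local invariants are zero at $z$. At each of $0,1,t_0,\dots,t_k$ they form a
line, spanned by a holomorphic section. The Euler characteristic gives
$\dim H(\cV\otimes\chi)=k+1$.

Put $\kappa=(x-z)^{-1/2}$. The functions $\kappa_z=\frac12(x-z)^{-3/2}$ and
$\kappa/(x-t_j)$ are locally exact. To see this it suffices to solve $Lh=\eta$ by
formal series, since the singular points are regular. At $0$, $1$ and $\infty$
the indicial factors of $x^i$, $(x-1)^i$ and $x^{-1/2-i}$ are
$-i(i-\epsilon)$, $i(i+\epsilon)$ and $i^2$; they are nonzero for $i\ge1$, and
only these terms are needed. At $z$ the factor of $(x-z)^{1/2+i}$ is
$p(z)(i^2-\frac14)\ne0$. At $t_j$ the value $h(t_j)$ accounts for a simple pole
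of $\eta$, because $m_j\ne0$, and the terms of order $i\ge2$ are then determined
recursively. By Lemma \ref{lem4.3} the classes
$$
e_0=\varrho\sqrt{p(z)}\,[\kappa_z],\qquad
e_j=\sqrt{m_j(z-t_j)}\,\Bigl[\frac{\kappa}{x-t_j}\Bigr],\qquad
\text{where }\varrho=\Bigl(\frac z{z-1}\Bigr)^{\epsilon},
$$
form a basis of $H(\cV\otimes\chi)$. Direct differentiation gives
$$
\cL\kappa=p(z)\kappa_{zz}+\Bigl(\frac{p'(z)}2-\epsilon\Bigr)\kappa_z
=\frac{\sqrt{p(z)}}{\varrho}\,\partial_z\bigl(\varrho\sqrt{p(z)}\,\kappa_z\bigr),
\qquad
\partial_z\frac{\sqrt{z-t_j}\,\kappa}{x-t_j}=\frac{\kappa_z}{\sqrt{z-t_j}} .
$$
By \eqref{4.1} and $[L\kappa]=0$, the Gauss--Manin connection in this basis is
$d+A$ with
\begin{equation}\label{5.1}
A=\sum_{j=1}^k(\varrho^{-1}E_{0j}-\varrho E_{j0})\,\omega_j,\qquad
\omega_j=\frac{\sqrt{m_j}\,dz}{\sqrt{z(z-1)(z-t_j)}} .
\end{equation}
Let $Z$ be the compact Riemann surface of the functions $\varrho$,
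$\sqrt{p(z)}$, $\sqrt{z-t_j}$. The forms $\varrho^{\pm1}\omega_j$ are square
integrable, as $\epsilon<\frac12$, and hence holomorphic on $Z$. Only those with
index $j$ are branched at $t_j$. Thus the $\omega_j$ are linearly independent,
and for $\epsilon=\frac13$ so are the $2k$ forms $\varrho^{\pm1}\omega_j$.
Therefore the values of $A$ generate $\mathfrak{so}_n(\C)$ if $\epsilon=0$, and
$\mathfrak{sl}_n(\C)$ if $\epsilon=\frac13$.

\subsection{Proof of Theorem \ref{thm2.1}}
Let $\epsilon=0$. Then $\chi$ has monodromy $\pm1$, and is the complexification
of a rational local system $\cW$ with the form $\langle1\rangle$. We have
$H(\cV_0\otimes\cW)\cong\langle c\rangle$ for some $c\in\Q\setminus\{0\}$
independent of $\nu$ and $z$. Multiplying $Q$ by an element of $K$, we may write
$Q\cong\langle c\rangle\perp\Lambda$. Choose $\nu$ for $\Lambda$ by Lemma
\ref{lem4.1}. For $z\notin D$ the system $\cW$ is constant on $D$, and Lemma
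\ref{lem4.2} shows that $\cH=H(\cV\otimes\cW)$ is isometric to $Q$. Lemma
\ref{lem4.4} applies to \eqref{5.1}. Its group $G$ is contained in $\SO(Q,\C)$
and has the same dimension, so they are equal. This proves (1).

For (2), the group $\SO_n(\C)$ is simple of real rank at least two. By
Margulis' arithmeticity theorem \cite[Chapter IX]{Mg}, $\Gamma$ is commensurable
with the group of integral points of a form of $\SO_n$ over a number field. This
form is compact at all infinite places except one, at which it gives
$\SO_n(\C)$. So the field has exactly one complex place. After conjugating its
embedding if necessary, the identification with $\SO_n(\C)$ is holomorphic. As
$n$ is odd, the form is $\SO(Q)$ for a quadratic form $Q$ \cite[\S2.3]{PR}.
Since $\Gamma$ is cocompact, $Q$ is anisotropic. Since $n\ge5$, the
Hasse--Minkowski theorem shows that the field has a real place. Hence (1)
applies. \qed

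\subsection{Proof of Theorem \ref{thm2.2}, (1)}
Let $\epsilon=\frac13$. The monodromy of $\chi$ consists of sixth roots of
unity. Letting them act on $W=\Q(\sqrt{-3})$ with its norm form, we get a
rational local system $\cW$ with $\cW\otimes\C=\chi\oplus\chi^{-1}$. The
quadratic plane $H(\cV_0\otimes\cW)$ has an isometry of order three, and so is
definite. Choose $\nu$ with $\Lambda_\nu\cong\pm\langle1,\dots,1\rangle$ of the
same sign. By Lemma \ref{lem4.2}, $\cH=H(\cV\otimes\cW)$ is definite at every
real place. Its complexification is the sum of $H(\cV\otimes\chi)$ and its dual.
Lemma \ref{lem4.4} applies to $A\oplus(-{}^t\!A)$, with $G\cong\SL_n(\C)$. \qed

\section{A linear system attached to rational elliptic surfaces}\label{sc6}
\subsection{The operator}
From now on $(\sigma_0,\beta)=(\frac16,\frac14)$. For $p=(a,b)\in\C^2$ let
$C_p$ be the cubic $Y^2=4X^3-aX-b$, and put $\Delta=a^3-27b^2$, $J=a^3/\Delta$.
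The classical Picard--Fuchs equation says that the periods of $dX/Y$ span the
functions $(a/b)^{1/2}y(J)$ with $\vartheta^2y=R_0y$. For any function
$F=(a/b)^{1/2}y(J)$ put
$$
\cD F=(b/a)^{1/2}(\vartheta^2y-R_0y)\,dJ/J .
$$
Let $\omega,\tau\omega$ be a local basis of periods. Since the Wronskian with
respect to $\vartheta$ is a constant $c_0\ne0$,
\begin{equation}\label{6.1}
\cD F=\frac{c_0}{\omega}\,d\Bigl(\frac{d(F/\omega)}{d\tau}\Bigr),\qquad
d\tau=27c_0\,\frac{2a\,db-3b\,da}{\omega^2\Delta}.
\end{equation}
In particular $F_1\cD F_2-F_2\cD F_1$ is exact. Near a point $p\ne0$ with
$\Delta=0$ we take $\omega$ holomorphic and nonzero, and then $e^{2\pi i\tau}$ is
a local coordinate at $J=\infty$. Equation \eqref{2.1} becomes $LF=0$, where
$L=\cD-\Phi$ and
$$
\Phi=\frac ba\sum_{j=1}^k\frac{m_j\,dJ}{(1-J)(J-t_j)}
=-\sum_{j=1}^k\frac{m_ja\,(2a\,db-3b\,da)}{a^3-t_j\Delta}.
$$
Fix points $p_j\in\C^2$ at which $J=t_j$ and $m_jb=(1-t_j)a$.

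Let $\cB\subset\C^{12}$ be the Zariski open set of pairs $g=(a(z),b(z))$ of
binary forms of degrees $4$ and $6$ in $z=(z_1,z_2)$ such that each of $\Delta$
and $a^3-t_j\Delta$ $(1\le j\le k)$ has twelve distinct zeros on $\P^1$. It is
not empty (cf.\ Section \ref{ssc7.3}). For $g\in\cB$ the forms $a$, $b$ are
coprime. Regard $g$ as a map $\C^2\to\C^2$, with Jacobian $\Jac$ of degree $8$.
By Euler's identity, $2a\,db-3b\,da$ is a constant multiple of
$\Jac\cdot(z_1dz_2-z_2dz_1)$. Hence $\Jac\ne0$ at the $12(k+1)$ zeros above.

We pull back $\cD$, $\Phi$, $L$ by $g$. Homogeneous functions of degree $-1$ are
sections of $\cO(-1)$, and these operators take them to meromorphic sections of
$\Omega^1(1)\cong\cO(-1)$. The kernel of $L$ is the complexification of the local
system $\cU_g=(a/b)^{1/2}(J\circ g)^*\cV$. Its sections are pull-backs of
holomorphic functions of $p$, so it extends across the zeros of $a$, $b$ and
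$\Jac$. At the $12(k+1)$ punctures its invariant sections are holomorphic.
Define $\cU_{0,g}$ in the same way from $\cV_0$.

The curves $C_{g(z)}$ form a rational elliptic surface with twelve nodal fibres.
Its Mordell--Weil group is the lattice $E_8$, generated by $240$ sections whose
coordinates are binary forms of degrees $2$ and $3$ \cite[\S10]{Si}. By the
Leray spectral sequence (cf.\ \cite{CZ}), $H(\cU_{0,g})$ is, up to a factor in
the form, the orthogonal complement of a fibre and the zero section in the
rational $H^2$ of the surface. So it is definite of dimension $8$, with a sign
independent of $g$. We fix $\nu$ with
$\Lambda_\nu\cong\pm\langle1,\dots,1\rangle$ of this sign. For a given $g$ we may
shrink $D$ so that it avoids the critical values of $J\circ g$. Then Lemma
\ref{lem4.2} applies with $e=12$, $W=\langle1\rangle$. Thus the spaces
$H(\cU_g)$ form a local system $\cH$ on $\cB$ of rank $12k+8$, with an
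$\oo$-lattice and a form definite at every real place.

\subsection{Variation of the sections}
The $240$ sections, being exceptional curves, deform uniquely with $g$. They and
the $24$ points of each $g^{-1}(p_j)$ form finite unramified coverings of $\cB$.
Let $\tilde\cB\to\cB$ be a connected finite unramified Galois covering which
trivialises them. Let $M$ be the Mordell--Weil group tensored with $\C$.

For a section $P$ put $u_P=\int^{P(z)}dX/Y$. This is a local section of
$\cO(-1)$ defined modulo periods. Near every $(z,g)$ it has a holomorphic branch,
also at a nodal fibre, because $P$ avoids the node. We extend $u_P$ linearly to
$P\in M$ and put $\mu_P=\cD u_P$.

Where $\Jac\ne0$, the pair $(p,g)=(g(z),g)$ is a local coordinate system. Let
$\delta$ be the differential in $g$ with $p$ fixed. It commutes with $\cD$ and
$L$, and annihilates the periods and the flat sections of $\cU_g$. In the
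coordinates $(z,g)$ the operator $\Jac\cdot\delta$ has holomorphic coefficients.
Hence $\mu_P$ and $\delta u_P$ are single-valued and rational in $z$, with poles
only at the zeros of $\Jac$, and
\begin{equation}\label{6.2}
\Jac\cdot\,\delta u_P\ \text{ is a binary form of degree $7$}.
\end{equation}
The following is a case of Manin's theorem of the kernel \cite{Mn}.
\begin{lem}\label{lem6.1}
For every $g$ the map $P\mapsto\mu_P$ is injective on $M$.
\end{lem}
\begin{proof}
For a section $P$, the differences of the branches of $u_P$ define a class in
$H^1$ of $\P^1\setminus\{\Delta=0\}$ with coefficients in the period lattice.
If it vanishes, some branch is single-valued. At a zero of $\Delta$ this branch
differs from a holomorphic one by an invariant period, so it is holomorphic. It
is then a global section of $\cO(-1)$, and $P=0$. Tensoring with $\C$, we see
that $M$ embeds in the cohomology with complex coefficients. If $\mu_P=0$, then
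every branch of $u_P$ is a complex combination of periods, and the class of $P$
is zero.
\end{proof}
Let $v_1,\dots,v_{12k}$ represent the points of $\bigcup_jg^{-1}(p_j)$ modulo
$\pm1$. For such a point $v$ over $p_j$ put
$$
\kappa_v=\frac{z_1dz_2-z_2dz_1}{\det(v,z)},\qquad
\alpha_v(P)=(\delta u_P)(v)=d\bigl(u_P(v)\bigr).
$$
If $P$ is a section, $\alpha_v(P)$ is the pull-back of $dX/Y$ by the morphism
$\tilde\cB\to C_{p_j}$, $g\mapsto P(v)$. A rational map from a smooth variety to
an elliptic curve is a morphism. Therefore \emph{the forms $\alpha_v(P)$ are
holomorphic on any smooth projective compactification of $\tilde\cB$.} By the
choice of $p_j$, for holomorphic sections $F_1,F_2$ of $\cO(-1)$ near $v$,
\begin{equation}\label{6.3}
\Res_vF_1\kappa_v=F_1(v),\qquad\Res_vF_1F_2\Phi=F_1(v)F_2(v).
\end{equation}
\begin{lem}\label{lem6.2}
There is a constant non-degenerate symmetric form $B$ on $M$ such that, for a
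basis $P_1,\dots,P_8$ with $B(P_r,P_s)=-\delta_{rs}$,
\begin{equation}\label{6.4}
\Phi\,\delta u_P=\sum_{i=1}^{12k}\alpha_{v_i}(P)\,\kappa_{v_i},\qquad
\delta\kappa_v=-\sum_{r=1}^8\alpha_v(P_r)\,\mu_{P_r}.
\end{equation}
\end{lem}
\begin{proof}
We evaluate $\delta$ on a fixed tangent vector. Since $\Phi$ is divisible by
$\Jac$, the form $\Phi\,\delta u_P$ has at most simple poles, at the $v_i$. By
\eqref{6.3} the two sides of the first identity differ by a holomorphic section
of $\Omega^1(1)$, which is zero.

It suffices to prove the second identity on the set $\cB'\subset\tilde\cB$ where
$\Jac$ has eight simple zeros $w_1,\dots,w_8$. This set is dense by Bertini's
theorem, since for $a$ with distinct factors the linear system $b\mapsto\Jac$
has no base point. By \eqref{6.1}, $s=(\tau-\tau(w_l))^{1/2}$ is a coordinate at
$w_l$. Let $N$ be the space of sections $\eta$ of $\Omega^1(1)$, holomorphic
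outside the $w_l$, such that
$$
\eta=\omega^{-1}\bigl(c_l(\eta)s^{-2}+O(1)\bigr)ds\qquad\text{at }w_l .
$$
The numbers $c_l(\eta)$ determine $\eta$, so $\dim N\le8$. Let $h_l(P)$ be the
coefficient of $s$ in $u_P/\omega$, which is independent of the branch. By
\eqref{6.1}, $\mu_P\in N$ and $c_l(\mu_P)=-c_0h_l(P)/2$. Lemma \ref{lem6.1} now
shows that $P\mapsto\mu_P$ is an isomorphism $M\to N$, and that $h_1,\dots,h_8$
are coordinates on $M$. Put
$$
(P,\eta)=\sum_l\Res_{w_l}u_P\eta,\qquad
B(P,P')=(P,\mu_{P'})=-\frac{c_0}2\sum_lh_l(P)h_l(P').
$$
Then $B$ is symmetric and non-degenerate. Write the residues as integrals over
contours fixed in the $\tau$-plane. Differentiating and integrating by parts, we
get
$$
dB(P,P')=\sum_l\Res_{w_l}\bigl(\delta u_P\,\mu_{P'}+\delta u_{P'}\,\mu_P\bigr).
$$
This is the sum of all residues of a rational form on $\P^1$. So $B$ is
constant.

Next, $\delta\kappa_v\in N$. Indeed, by \eqref{6.3} the polar part of $\kappa_v$
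in the coordinates $(p,g)$ does not depend on $g$, so $\delta\kappa_v$ has no
pole at $v$. Near $w_l$ write $\kappa_v=\omega^{-1}df$ with $f$ holomorphic.
Then $\delta\kappa_v=\omega^{-1}d(\delta f)$, and $\delta f$ has at most a simple
pole. Finally, differentiate the identity $\sum_l\Res_{w_l}u_P\kappa_v=0$ and
use the residue theorem:
$$
(P,\delta\kappa_v)=-\sum_l\Res_{w_l}\delta u_P\,\kappa_v
=\Res_v\delta u_P\,\kappa_v=\alpha_v(P).
$$
This determines the element $\delta\kappa_v$ of $N$ and gives the second
identity.
\end{proof}

\subsection{The Gauss--Manin connection}
Let $O_j$ be the space of odd functions on $g^{-1}(p_j)$. Identify
$O=\bigoplus O_j$ with $\C^{12k}$ by the values at the $v_i$, and regard $\alpha$
as a one-form with values in $\Hom(M,O)$.
\begin{prop}\label{prop6.3}
At every point of $\tilde\cB$ the classes $[\mu_{P_r}]$, $[\kappa_{v_i}]$ form a
basis of $\cH\otimes_K\C$. The Gauss--Manin connection on the resulting trivial
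bundle with fibre $M\oplus O$ is $d+A$, where
$$
A=\begin{pmatrix}0&-{}^t\alpha\\ \alpha&0\end{pmatrix}.
$$
\end{prop}
\begin{proof}
Let $\eta$ be a local section of $\Omega^1(1)$ with at most simple poles at the
$v_i$. Then $LF=\eta$ has local holomorphic solutions $F=\omega h$. At a zero of
$\Delta$, with $s=e^{2\pi i\tau}$, the equation reads
$(s\,d/ds)^2h+O(s)h=O(s)$. At $v_i$, with $s=\tau-\tau(v_i)$, it reads
$sh''+f_1h=f_2$, where $f_1,f_2$ are holomorphic and $f_1(0)\ne0$. Both have power
series solutions. At any other point, including a zero of $\Jac$, a constant
multiple of $F_2\int F_1\eta-F_1\int F_2\eta$ is a solution, $F_1,F_2$ being a
basis of $\cU_g$. Thus $\kappa_v$ is locally exact, and so is
$\mu_P=Lu_P+\Phi u_P$.

The $\kappa_{v_i}$ and $\mu_{P_r}$ are linearly independent, by their poles at the
$v_i$ and Lemma \ref{lem6.1}. By Lemma \ref{lem4.3} so are their classes, and
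their number is the rank of $\cH$. By \eqref{4.1},
$\nabla[\mu_P]=[\cD\delta u_P]=[\Phi\,\delta u_P]$ and
$\nabla[\kappa_v]=[\delta\kappa_v]$. Now use \eqref{6.4}.
\end{proof}

\section{Proofs of Theorems \ref{thm2.3} and \ref{thm2.2}, (2)}\label{sc7}
\subsection{The span of the coefficients}
Let $g$ vary so that a zero $w$ of $\Jac$ keeps its multiplicity $e-1$, and put
$\tau_w=\tau(g(w))$. Then $h=u_P/\omega$ is holomorphic in
$s=(\tau-\tau_w)^{1/e}$ and $g$. The chain rule gives
\begin{equation}\label{7.1}
\delta h=-\frac{dh}{d\tau}\,d\tau_w+(\text{holomorphic at }w).
\end{equation}
\begin{lem}\label{lem7.1}
Let $\cB_1\subset\tilde\cB$ be a connected locally closed submanifold along which
the zeros of $\Jac$ keep their multiplicities and no $\tau_w$ is constant. Fix
$j$. If $\alpha_v(P)$ vanishes on $\cB_1$ for all $v\in g^{-1}(p_j)$, then
$P=0$.
\end{lem}
\begin{proof}
Along $\cB_1$ the binary form \eqref{6.2} has twelve zeros, so $\delta u_P=0$.
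By \eqref{7.1} and \eqref{6.1}, $\mu_P$ has no pole for general $g\in\cB_1$.
Hence $\mu_P=0$, and $P=0$ by Lemma \ref{lem6.1}.
\end{proof}
\begin{lem}\label{lem7.2}
Let $\mathfrak a$ be a subspace of $\bigoplus_{j=1}^k\Hom(V_0,V_j)$. Suppose that
for each $j\ge1$ the $j$th components of its elements have no common kernel, and
that $\mathfrak a$ is invariant under a group $N_j$ acting irreducibly and
nontrivially on $V_j$ and trivially on the other $V_i$. Then $\mathfrak a$ is the
whole space.
\end{lem}
\begin{proof}
The $j$th summand is an isotypic component for $N_j$. So the projection of
$\mathfrak a$ to it lies in $\mathfrak a$, and has the form $V'\otimes V_j$ with
$V'\subset V_0^*$. As there is no common kernel, $V'=V_0^*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2.3}}
On $\cB'$ the differentials of $\tau_l=\tau_{w_l}$ $(1\le l\le8)$ are linearly
independent. Indeed, by \eqref{6.1}, $d\tau_l(\dot a,\dot b)$ is a nonzero
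multiple of $(2a\dot b-3b\dot a)(w_l)$. Since $a,b$ are coprime,
$2a\dot b-3b\dot a$ can be any binary form of degree $10$.

Let $\mathfrak a\subset\Hom(M,O)$ be the span of the values of $\alpha$. It is
invariant under the Galois group $\Pi$ of $\tilde\cB\to\cB$. Let $N_j$ be the
normal subgroup of $\Pi$ acting trivially on $M$ and on $g^{-1}(p_i)$ for all
$i\ne j$. Replacing $b$ by $cb$ leaves the $w_l$ fixed and multiplies $J/(J-1)$
by $c^{-2}$. Start from a $g$ for which the values $J(g(w_l))$ are general. We
can then choose $c$ so that one of these values is $t_j$ and none of the others
is among $t_0,\dots,t_k$. A small loop around this $c$ gives an element of $N_j$
which exchanges two points $v\ne\pm v'$ of $g^{-1}(p_j)$, exchanges $-v$ and
$-v'$, and fixes the rest. The triples $(g,v,v')$ with $g\in\C^{12}$,
$\det(v,v')\ne0$ and $g(v)=g(v')=p_j$ form an affine bundle over $\GL_2(\C)$,
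which is irreducible. So $\Pi$ is transitive on the pairs $v\ne\pm v'$, and
$N_j$ induces all such exchanges. They generate the Weyl group of type $D_{12}$,
which is irreducible on $O_j$. By Lemmas \ref{lem7.1} and \ref{lem7.2},
$\mathfrak a=\Hom(M,O)$.

Thus the values of $A$ span the off-diagonal part $\mathfrak p$ of
$\mathfrak{so}(M\oplus O)$. Since $\mathfrak p+[\mathfrak p,\mathfrak p]$ is an
ideal, they generate $\mathfrak{so}_{12k+8}(\C)$. Let $Z$ be a smooth projective
compactification of $\tilde\cB$. Proposition \ref{prop6.3} and Lemma
\ref{lem4.4} give $\Gamma$ and a map $f:Z\to G/\Gamma$ with Zariski dense
monodromy.

By \eqref{6.4}, a tangent vector to $\cB'$ is annihilated by $\alpha$ if and only
if it makes all $\delta u_P$ vanish. As $H^0(\cO(-1))=0$, this means that no
$\delta u_P$ has a pole. By \eqref{7.1}, and since no $h_l$ is zero on $M$, it
means that the vector is annihilated by $d\tau_1,\dots,d\tau_8$. So $f$ has
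generic rank $8$. For $1\le d\le8$ let $Z_d\subset Z$ be a general complete
intersection of very ample divisors, of dimension $d$. Then $\dim f(Z_d)=d$. By
the Lefschetz theorem $\pi_1(Z_d)\to\pi_1(Z)$ is onto, so $f(Z_d)$ is
non-degenerate.

It remains to show that $f(Z_d)$ is of general type. As the image of a
projective manifold it is Moishezon, and has a projective desingularisation $S$.
The invariant one-forms of $G/\Gamma$ span the cotangent space of $S$ at a
general point, so the Albanese map of $S$ is generically finite onto its image.
By \cite[Theorem 13]{Kw}, a finite unramified covering of $S$ is then birational
to $T\times S'$, where $T$ is an abelian variety and $S'$ is a projective
manifold of general type. Holomorphic forms are birational invariants, so we get
a system \eqref{1.1} on $T\times S'$, of generic rank $d$ and with Zariski dense
monodromy. The image of $\pi_1(T)$ is central in the monodromy group, hence in
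$G$, and is therefore finite. So $\Psi$ is single-valued on a finite covering of
$T$, and is constant along $T$. Since the rank is $d$, we have $\dim T=0$. \qed

\subsection{Proof of Theorem \ref{thm2.2}, (2)}\label{ssc7.3}
Let $k=n-1$. The reflection group $G_4\subset\GL_2(\C)$ of \cite{ST} is
isomorphic to $\SL_2(\mathbb F_3)$, contains $-1$, and has the basic invariants
$$
a_0=z_1^4+8z_1z_2^3,\qquad b_0=z_1^6-20z_1^3z_2^3-8z_2^6,
$$
which satisfy $a_0^3-b_0^2=64z_2^3(z_1^3-z_2^3)^3$. Put $g_c=(a_0,cb_0)$,
$c\ne0$. Its Jacobian has four double zeros, at which $J=1/(1-27c^2)$. So
$g_c\in\cB$ unless this value is one of $t_0,\dots,t_k$. Let $\cB_1$ be a
component of the inverse image of this pencil in $\tilde\cB$, and $Z$ its smooth
completion. Lemma \ref{lem7.1} applies to $\cB_1$.

Over $\cB_1$ the group $G_4$ acts by substitution in $z$ on $M$, on each $O_j$
and on $\cH$. The action on $\cH$ is flat and defined over $K$, and the
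trivialisation of Proposition \ref{prop6.3} is equivariant. The form $B$ is
invariant as well: its definition by residues is compatible with all linear
substitutions on the dense set $\cB'$, and it is constant.

There are three irreducible representations of $G_4$ on which $-1$ acts as $-1$,
all of dimension two. They are the reflection representation $V$, its conjugate
$\bar V$, and a symplectic one $\rho$ with rational character. As $G_4$ is simply
transitive on $g_c^{-1}(p_j)$, each of them occurs twice in $O_j$. To find $M$,
let $h\in G_4$ be non-scalar, with eigenvalues $\lambda_1,\lambda_2$. The zeros
of $\Delta$ form a free orbit of $G_4/\{\pm1\}$, so the two fibres preserved by
$h$ are smooth. On them $h$ acts as multiplication by $\lambda_i^{\pm1}$. The
fixed locus of $h$ on the surface thus has Euler number
$\sum|1-\lambda_i|^2=4-\tr h-\overline{\tr h}$. By the Lefschetz formula this
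equals $4+\tr(h|M)$. Hence $M\oplus V\oplus\bar V\cong O_j$, and $\rho$ occurs
twice in $M$.

Write the $\rho$-isotypic parts of $M$ and $O_j$ as $\rho\otimes V_0$ and
$\rho\otimes V_j$. The symmetric forms make $V_0,\dots,V_k$ symplectic planes. On
this part $A$ takes values in the off-diagonal subspace
$\bigoplus_{j\ge1}\Hom(V_0,V_j)$ of $\mathfrak{sp}(V_0\oplus\dots\oplus V_k)$.

Let $N_j$ be the normal subgroup of the fundamental group of the punctured
$c$-line generated by the loops around the roots of $(1-27c^2)t_j=1$. It acts
trivially on $M$ and on $O_i$ for $i\ne j$. Write $p_j=(a_j,b_j)$. The sets
$g_c^{-1}(p_j)$ are the $G_4$-orbits on the curve $a_0=a_j$, which is irreducible
because $a_0$ has distinct factors. So the monodromy group of $g_c^{-1}(p_j)$ is
the whole group of right translations of $G_4$. A loop around a root of
$(1-27c^2)t_j=1$ acts with order three, since $(a_j,b_j/c)$ there crosses the
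branch curve $a^3=b^2$ of $g_1$ transversally. A normal subgroup of
$\SL_2(\mathbb F_3)$ containing an element of order three is the whole group.
Hence $N_j$ acts on $V_j$ through the irreducible representation $\rho^*$.

By Lemmas \ref{lem7.1} and \ref{lem7.2}, the values of $A$ span the off-diagonal
subspace, and so generate $\mathfrak{sp}_{2n}(\C)$. The character of $\rho$ is
rational, so the $\rho$-isotypic part of $\cH$ is defined over $K$. It inherits a
lattice and a form definite at the real places. Lemma \ref{lem4.4}, applied to
this part on $Z$, completes the proof. \qed

\end{document}
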